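# The Lipschitz Hauptvermutung for Polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hauptvermutung for polyhedra in the Lipschitz category. If the intrinsic strata of two compact polyhedra are Lipschitz manifolds, none of dimension four, then every homeomorphism between the polyhedra is a limit of bi-Lipschitz homeomorphisms. Neither hypothesis can be dropped, and Sullivan's theorem is the case of a single stratum. The proof shows, in all dimensions, that the neighborhood of a stratum carries no obstruction to making a homeomorphism bi-Lipschitz. Applications include a bi-Lipschitz local triviality theorem, a criterion for the bi-Lipschitz equivalence of arbitrary compact polyhedra, and a Lipschitz classification of neighborhood germs.

**Contents**

1. Introduction
2. Definitions and the main results
3. Teardrop coordinates
4. Pulling back controlled homeomorphisms
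5. Straightening near the core
6. Approximation of stratum preserving homeomorphisms
7. Stratifications of polyhedra
8. Examples

## 1. Introduction

If two polyhedra are homeomorphic, how good a homeomorphism can one find between them?

The Hauptvermutung predicted a piecewise linear one. Milnor [13] disproved this with Reidemeister torsion, and Kirby and Siebenmann [11] disproved it for manifolds. The work of Anderson and Hsiang [2] shows that there are obstructions of two kinds. Some belong to the individual manifold strata of the polyhedron. The others come from the algebraic $K$-theory of the links, and belong to the neighborhoods of the strata.

For manifolds of dimension other than four, Sullivan [19] proved that the prediction becomes true when "piecewise linear" is replaced by "bi-Lipschitz". Two phenomena are known to prevent this from holding for all polyhedra. One is dimension four, by Donaldson and Sullivan [5]. The other, observed by Siebenmann and Sullivan [18], is that a triangulated manifold, such as the double suspension of a homology sphere, need not be a Lipschitz manifold at all. Both take place inside a single stratum.

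We show that there is no third phenomenon. When the intrinsic strata are Lipschitz manifolds and none has dimension four, homeomorphic polyhedra are bi-Lipschitz homeomorphic, whatever the number of strata and whatever the links. In particular, every bi-Lipschitz invariant of such polyhedra is a topological invariant. For arbitrary polyhedra, the bi-Lipschitz classification reduces, apart from the four-dimensional stratum, to a stratified topological classification of the kind studied in [21].

Our starting point is the description of neighborhoods by Hughes, Taylor, Weinberger and Williams [8]. A neighborhood of a stratum $B$ is the teardrop of a manifold approximate fibration over $B\times\mathbb R$, and equivalence of germs amounts to controlled homeomorphism. Control limits how far points move, but the homeomorphism may become arbitrarily complicated as one approaches $B$. A bi-Lipschitz homeomorphism must have bounded distortion at every scale. To achieve this we keep one slab of the given homeomorphism and discard everything between that slab and $B$. We then rebuild the discarded part by pulling the slab back along immersions which are corrugated at finer and finer scales. One regular homotopy, used repeatedly, joins each scale to the next. This is the source of the uniform bound.

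Several ingredients have a history. Pulling back a homeomorphism along an immersed torus is Kirby's idea [10]. The commutators in §4 are of the kind used in the wrapping constructions of Edwards and Kirby [6] and Siebenmann [17]. Comparing a structure over a torus with its finite covers is a standard device of controlled topology (see [7], [11]). Sullivan obtained Lipschitz bounds from periodicity over hyperbolic manifolds, and at an isolated singular point our construction reduces to the familiar periodic extension. The closest earlier results on singular spaces known to us are the equivariant Lipschitz theory announced by Rothenberg and Weinberger [16], and Alattar's Lipschitz version [1] of Siebenmann's deformation theorem. The latter concerns maps which are already locally bi-Lipschitz. We use neither.

All the stratified spaces to which our results apply are locally conelike. We make no claim about those homotopically stratified spaces of Quinn [15] which are not.

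## 2. Definitions and the main results

Spaces are locally compact separable metric spaces. Euclidean spaces have their usual metric, and other products have the sum metric. A homeomorphism between open sets is *LIP at* a point if it is bi-Lipschitz on some neighborhood of that point. It is *LIP* if it is LIP at every point, and it is then bi-Lipschitz on every compact set. A *Lipschitz $i$-manifold* is a space which is locally LIP homeomorphic to open subsets of $\mathbb R^i$.

A *cone* is a proper metric space $Z$ with a vertex $v$ and a continuous action $z\mapsto tz$ of the multiplicative monoid $[0,\infty)$ such that
$$0z=v,\qquad d(tz,tz')=t\,d(z,z'),\qquad d(tz,z)\le |t-1|\,|z|,$$
where $|z|=d(z,v)$. Closed conical subsets of Euclidean space are cones, and so are products of cones. The *link* $K=\{|z|=1\}$ is compact and has diameter at most $2$. For $k,k'\in K$ and $t\ge t'\ge0$, the triangle inequality gives
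$$\tfrac13\big(t-t'+t'd(k,k')\big)\ \le\ d(tk,t'k')\ \le\ t-t'+t'd(k,k').\tag{1}$$

A *stratified space* is a space with a filtration $\emptyset=X^{-1}\subseteq X^0\subseteq\dots\subseteq X^n=X$ by closed subsets. Its *strata* are the sets $X_i=X^i\setminus X^{i-1}$. A map $X\to Y$ is *stratum preserving* if it carries each $X_i$ into $Y_i$.

A *chart* at a point of $X_i$ is a stratum preserving homeomorphism from an open neighborhood of the point onto an open subset of $\mathbb R^i\times Z$. Here $Z$ is a cone, the $i$-th stratum is $\mathbb R^i\times v$, and the other strata have the form $\mathbb R^i\times Z_m$, $m>i$, with $Z_m$ invariant under positive dilations. The space $X$ is *locally conelike* (a CS set [17]) if it has a chart at every point. It is *Lipschitz conelike* if it has a LIP chart at every point. In that case its strata are Lipschitz manifolds and its open subsets are Lipschitz conelike.

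A *polyhedron* is the space of a finite simplicial complex in a Euclidean space, with the induced metric. A stratification is *polyhedral* if the $X^i$ are subcomplexes of some triangulation.

Call two points of a polyhedron equivalent if they have homeomorphic pointed open neighborhoods. The $i$-th *intrinsic stratum* is the union of the equivalence classes of dimension $i$. Using LIP homeomorphisms in this definition gives the *Lipschitz strata*. Both stratifications are polyhedral and locally conelike (Lemma 7.1). Thus each intrinsic stratum is a triangulated topological manifold. It is a Lipschitz manifold if, for example, it is a PL manifold.

We can now state the main results.

**Theorem 2.1 (Lipschitz Hauptvermutung).** *Let $X$ and $Y$ be polyhedra whose intrinsic strata are Lipschitz manifolds in the induced metrics, and suppose that $X$ has no intrinsic stratum of dimension four. Then every homeomorphism $h:X\to Y$ is a uniform limit of bi-Lipschitz homeomorphisms isotopic to $h$.*

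If $X$ satisfies these hypotheses, then so does every polyhedron bi-Lipschitz homeomorphic to $X$. The hypothesis on $Y$ is therefore necessary as well as sufficient.

Theorem 2.1 follows from the next two theorems. The first has nothing to do with triangulations.

**Theorem 2.2 (Lipschitz Approximation).** *Let $h:X\to Y$ be a stratum preserving homeomorphism between Lipschitz conelike spaces. Suppose that $X_4=\emptyset$ or that $h|:X_4\to Y_4$ is LIP. For every continuous $\epsilon:X\to(0,\infty)$ there is a stratum preserving homeomorphism $u$ of $X$ such that $hu$ is LIP and $d(u(x),x)<\epsilon(x)$ for all $x$. If the restriction of $h$ to the lowest nonempty stratum is LIP, then $u$ may be taken to be the identity on that stratum.*

A stratified space is *locally homogeneous* if any two points in the same component of a stratum have pointed open neighborhoods which are homeomorphic by a stratum preserving map. Locally conelike spaces have this property.

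**Theorem 2.3 (Lipschitz Local Triviality).** *Let $X$ be a polyhedron with a locally homogeneous polyhedral stratification in which each $X_i$ is a Lipschitz $i$-manifold. If $X_4$ is closed in $X$ (for instance, empty), then $X$ is Lipschitz conelike.*

With no hypothesis on the polyhedra we have the following criterion.

**Theorem 2.4 (Lipschitz Classification).** *Two polyhedra are bi-Lipschitz homeomorphic if and only if there is a homeomorphism between them which preserves the Lipschitz strata and whose restriction to the four-dimensional one, if there is one, is LIP.*

Finally we return to two strata. Recall from [8] that a *manifold stratified pair* $(X,B)$ has manifold strata $B$ and $X\setminus B$, that $B$ is forward tame, and that its homotopy link is a fibration with finitely dominated fibres. Two such pairs $(X,B)$ and $(Y,B)$ are *germ equivalent* if $B$ has open neighborhoods in $X$ and $Y$ which are homeomorphic by a map fixing $B$ pointwise.

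**Corollary 2.5 (Lipschitz Germs).** *Let $B$ be a closed PL manifold. Let $(X,B)$ and $(Y,B)$ be polyhedral manifold stratified pairs whose top strata are PL manifolds of dimension $n\ge5$, with $n>\dim B$. Then both pairs are Lipschitz conelike. If they are germ equivalent, then they are germ equivalent by a bi-Lipschitz homeomorphism.*

For such pairs, therefore, the classification by manifold approximate fibrations in [8, Theorem 2.2] is also the classification up to bi-Lipschitz equivalence.

The main technical result is the Straightening Theorem 5.3. It is proved in §§3–5 and has no dimension restriction. Theorem 2.2 is deduced from it in §6, and the remaining results are proved in §7.

## 3. Teardrop coordinates

In this section we put a homeomorphism between two conical neighborhoods into controlled form over a slab. The following data are fixed until the end of §5.

**Data 3.1.** Let $j\ge0$, and let $Z,Z'$ be cones with links $K,K'$. The *core* of $\mathbb R^j\times Z$ or $\mathbb R^j\times Z'$ is the product of $\mathbb R^j$ with the vertex. Let $h:W\to W'$ be a homeomorphism between open neighborhoods of the two cores, which is the identity on the core and is LIP off the core.

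We also suppose that $K$ and $K'$ are partitioned into sets $K_m$ and $K'_m$, and that they have a common subset $K_*$, which may be empty. A map is *admissible* if

1. it sends each point $(x,tk)$ of its domain with $t>0$ and $k\in K_m$ to a point $(x',t'k')$ with $t'>0$ and $k'\in K'_m$, and
2. it fixes each point $(x,tk)$ of its domain with $k\in K_*$.

We assume that $h$ is admissible.

Write $P=\mathbb R^j\times\mathbb R$, with coordinates $(x,r)$, and $S(a)=\mathbb R^j\times[-a,a]$. The space $\mathbb R^j\times Z$ is the teardrop of the projection $K\times P\to P$ in the sense of [8], except that we place the core at $r=-\infty$.

**Definition 3.2.** Let $e$ be a homeomorphism from an open subset of $K\times P$ onto an open subset of $K'\times P$. Let $V\subseteq P$, and suppose that $e$ is defined on $K\times V$ and $e^{-1}$ is defined on $K'\times V$. We say that $e$ is *$\delta$-controlled over $V$* if these two restrictions change the $P$-coordinate by at most $\delta$. We say that $e$ is *$\Lambda$-bi-Lipschitz over $V$* if they are both $\Lambda$-Lipschitz.

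**Lemma 3.3.** *Let $R\ge5$, let $0<\delta<1$, and let $N\subseteq W$ be a neighborhood of the core. There is a function $T:P\to(0,\infty)$ such that the formula*
$$(k,x,r)\mapsto(x,T(x,r)k)$$
*defines LIP homeomorphisms of $K\times P$ and $K'\times P$ onto the complements of the cores, with the following properties.*

1. *For $r$ less than some constant, $T(x,r)=\tau(x)2^r$ with $\tau$ smooth and positive.*
2. *The sets $\{r\le R\}$ lie in $N$ and $W'$ respectively. On them, $h$ and $h^{-1}$ change $x$ by less than $\delta$.*
3. *For $|c|\le R$, both $h$ and $h^{-1}$ carry $\{r\le c\}$ into $\{r\le c+\delta\}$.*
4. *$h$ is $\delta$-controlled over $S(R)$.*

*Proof.* Put $\theta=\delta/4$, and choose an integer $M$ with $M\theta\ge R+2$. Every neighborhood of a core contains a set $\{(x,z):|z|\le t(x)\}$ with $t$ smooth and positive. We may therefore choose smooth functions $t_M>t_{M-1}>\dots>t_{-M}>0$, one after another, so that the corresponding sets $N_i\subseteq\mathbb R^j\times Z$ and $N'_i\subseteq\mathbb R^j\times Z'$ satisfy
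$$N_M\subseteq N,\qquad N'_M\subseteq W',\qquad h(N_{i-1})\subseteq N'_i,\qquad h^{-1}(N'_{i-1})\subseteq N_i.$$
We take $t_M$ so small that $h|N_M$ and $h^{-1}|N'_M$ change $x$ by less than $\delta/2$.

Set $T(x,i\theta)=t_i(x)$, and interpolate linearly in $r$. Extend by $2^{r+M\theta}t_{-M}(x)$ for $r\le-M\theta$, and by $2^{r-M\theta}t_M(x)$ for $r\ge M\theta$. The resulting coordinates are LIP by (1), and properties 1 and 2 hold.

If $|c|\le R+1$, the displayed inclusions show that $h^{\pm1}$ carries $\{r\le c\}$ into $\{r\le c+2\theta\}$. This gives property 3. Applied to $h$ and $h^{-1}$ together, it also shows that over $S(R)$ neither map changes $r$ by more than $2\theta=\delta/2$. This gives property 4. ∎

The same function $T$ is used for both cones. In these coordinates, therefore, a map is admissible when it respects the partitions and is the identity on the part of $K_*\times P$ in its domain.

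## 4. Pulling back controlled homeomorphisms

A homeomorphism with fine control can be pulled back along an immersion of the base. The purpose of this section is to interpolate between the pullbacks along two regularly homotopic immersions, with an estimate on the distortion (Proposition 4.3). The control needed depends only on the regular homotopy, and not on the distortion of $h$.

**Definition 4.1.** Let $A\ge1$. A smooth immersion $b:S(5)\to P$ is *$A$-bounded* if $Db$, $(Db)^{-1}$ and $D^2b$ have norm at most $A$ everywhere. A smooth regular homotopy $b_s$, $0\le s\le1$, is *$A$-bounded* if each $b_s$ is $A$-bounded and $\partial_sb_s$ and $\partial_sDb_s$ have norm at most $A$.

Put $\rho=1/(10A^2)$. If $b$ is $A$-bounded and $y\in S(4)$, then $Db$ differs from $Db(y)$ by at most $1/(10A)$ on the ball $B(y,\rho)$. By the inverse function theorem, $b$ maps this ball $2A$-bi-Lipschitzly onto a set containing $B(b(y),\rho/2A)$.

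Suppose that $h$ is $\delta$-controlled over the image of $b$, and that $\eta=2A\delta$ is less than $\rho/2$. For $y\in S(4)$ we define the *pullback* by
$$(b^*h)(k,y)=(k',y')\quad\Longleftrightarrow\quad h(k,b(y))=(k',b(y'))\ \text{ and }\ |y'-y|<\rho.\tag{2}$$
There is exactly one such pair $(k',y')$, and it satisfies $|y'-y|\le\eta$. The pullback $b^*(h^{-1})$ is defined in the same way.

**Lemma 4.2.** *The pullback $b^*h$ restricts to an admissible LIP homeomorphism between open sets, with inverse $b^*(h^{-1})$, which is $\eta$-controlled over $S(3)$. If $V\subseteq S(3)$ and $h$ is $\Lambda$-bi-Lipschitz over $b(V)$, then $b^*h$ is bi-Lipschitz over $V$ with a constant depending only on $A$ and $\Lambda$.*

*Proof.* Locally, $b^*h$ is the composition of $\mathrm{id}\times b$, the map $h$, and a local inverse of $\mathrm{id}\times b$. Condition (2) is symmetric. Hence $b^*h$ and $b^*(h^{-1})$ are mutually inverse LIP homeomorphisms between the open sets on which both $y$ and $y'$ lie in the interior of $S(4)$. These sets contain everything over $S(3)$. Admissibility is clear from (2).

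Let $p_1=(k_1,y_1)$ and $p_2=(k_2,y_2)$ lie over $V$. If $|y_1-y_2|\ge\rho/2$, their images are at distance at most $2+|y_1-y_2|+2\eta$. This is at most a constant depending on $A$ times $d(p_1,p_2)$. If $|y_1-y_2|<\rho/2$, the base points of both images lie in $B(y_1,\rho)$, so the images are at distance at most $2A\cdot\Lambda\cdot A\cdot d(p_1,p_2)$. The same argument applies to the inverse. ∎

**Proposition 4.3 (Interpolation).** *For every $A$ there is $\delta\in(0,1/100)$ with the following property. Let $b_s$ be an $A$-bounded regular homotopy, and let $h$ be $\delta$-controlled over the union of the images of the $b_s$. Then there is an admissible LIP homeomorphism $f$, which is $\frac1{100}$-controlled over $S(2)$, such that:*

1. *$f^{\pm1}=(b_0^*h)^{\pm1}$ over $\mathbb R^j\times[\frac12,2]$.*
2. *$f=b_1^*h$ over $S(\frac15)$.*
3. *Let $E\subseteq\mathbb R^j$, and let $E^+$ be its $1$-neighborhood. If $h$ is $\Lambda$-bi-Lipschitz over $\bigcup_sb_s(E^+\times[-3,3])$, then $f$ is bi-Lipschitz over $E\times[-2,2]$ with a constant depending only on $A$ and $\Lambda$.*

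*Proof.* Let $L$ be a large integer, and write $\beta_n=b_{n/L}$ for $0\le n\le L$. For $y\in S(4)$ and $n<L$, let $\psi_n(y)$ be the unique point of $B(y,\rho)$ with
$$\beta_n(\psi_n(y))=\beta_{n+1}(y).$$
It exists when $A/L<\rho/2A$, and $|\psi_n(y)-y|\le2A^2/L$. Since $D\psi_n(y)=D\beta_n(\psi_n(y))^{-1}D\beta_{n+1}(y)$, we also have $\|D\psi_n-I\|\le3A^4/L$.

Fix a smooth function $\chi:\mathbb R\to[0,1]$ which is $1$ on $[-\frac14,\frac14]$ and $0$ outside $(-\frac13,\frac13)$. For $y=(x,r)$ put
$$\varphi_n(y)=y+\chi(r)\,(\psi_n(y)-y).$$
Choose $L$, depending only on $A$, so that $\|D\varphi_n-I\|\le\frac12$ and $\varphi_n$ moves points by at most $\frac1{100}$. Then $\varphi_n$ is a $2$-bi-Lipschitz diffeomorphism of $P$ which is the identity outside $S(\frac13)$. We let it act on $K\times P$ and $K'\times P$ through the second factor.

Now choose $\delta$ so that $\eta=2A\delta$ satisfies $\eta<\rho/2$ and $(3L+1)\eta\le\frac1{100}$. Put $e_n=\beta_n^*h$. We claim that
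$$\varphi_n^{-1}e_n\varphi_n=e_{n+1}\quad\text{over }S(\tfrac15).\tag{3}$$
Indeed, let $y\in S(\frac15)$ and $e_{n+1}(k,y)=(k',y')$. Then $y'\in S(\frac14)$, so $\varphi_n=\psi_n$ at $y$ and at $y'$. Hence
$$h(k,\beta_n\varphi_n(y))=(k',\beta_n\varphi_n(y')),\qquad|\varphi_n(y')-\varphi_n(y)|\le2\eta<\rho.$$
By (2), this says that $e_n(k,\varphi_n(y))=(k',\varphi_n(y'))$, which proves (3).

Consider the commutator
$$w_n=\varphi_n^{-1}\,e_n\,\varphi_n\,e_n^{-1}.$$
The homeomorphism $e_n\varphi_ne_n^{-1}$ of the image of $e_n$ is the identity where $|r|\ge\frac25$. So $w_n$ extends by the identity to a LIP homeomorphism of $K'\times P$. It respects the partition of $K'$. It is the identity on $K_*\times P$, because $e_n$ is the identity there.

The map $w_n$ changes the $P$-coordinate by at most $3\eta$. The factor $e_n^{-1}$ contributes at most $\eta$. The factor $\varphi_n^{-1}e_n\varphi_n$ contributes at most $2\eta$, since $\varphi_n^{-1}$ is $2$-Lipschitz.

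Define
$$f=w_{L-1}\cdots w_1w_0\,e_0.$$
This is admissible, LIP, and $(3L+1)\eta$-controlled over $S(2)$. Property 1 holds because the $w_n$ are the identity where $|r|\ge\frac25$. By (3) we have $w_ne_n=e_{n+1}$ over $S(\frac15)$, and property 2 follows by induction on $n$.

Over $S(2)$, each of $f$ and $f^{-1}$ is a composition of $4L+1$ maps of the form $e_n^{\pm1}$ or $\varphi_n^{\pm1}$. As these are applied in turn, the $P$-coordinate stays within $\frac1{10}$ of its initial value. A point over $E\times[-2,2]$ therefore stays over $E^+\times[-3,3]$. Lemma 4.2 bounds the Lipschitz constant of every factor there, and $L$ depends only on $A$. This proves property 3. ∎

## 5. Straightening near the core

We now construct one regular homotopy for each scale, with bounds independent of the scale, and stack the resulting interpolations. We need the classification of immersions of open manifolds in codimension zero. It is due to Hirsch and Poenaru, and is the equidimensional case of the main theorem of Phillips [14].

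**Proposition 5.1 (Immersion Theorem).** *Let $M$ and $M'$ be smooth manifolds of the same dimension, without boundary, such that $M$ has no compact component. The derivative induces a bijection from the regular homotopy classes of immersions $M\to M'$ to the homotopy classes of fibrewise isomorphisms $TM\to TM'$.*

**Lemma 5.2.** *There are constants $A$ and $R\ge5$, positive integers $a_0=1$, $a_1$, and $a_m=2^{m-1}a_1$ for $m\ge1$, and $A$-bounded regular homotopies $b^m_s:S(5)\to P$ for $m\ge0$, such that:*

1. *$b^0_0$ is the inclusion.*
2. *$b^m_1(a_mx,r)=b^{m+1}_0(a_{m+1}x,r+1)$ for $|r|\le4$.*
3. *$|b^m_s(a_mx,r)-(x,0)|\le R$ for all $m,s,x,r$.*

*Proof.* Let $T^j=\mathbb R^j/\mathbb Z^j$, and regard maps on $T^j\times\mathbb R$ as periodic maps on $P$. All tangent bundles here have standard trivializations, so derivatives of immersions are maps to $GL_{j+1}(\mathbb R)$.

By Proposition 5.1 there is an immersion $\gamma_0:T^j\times\mathbb R\to P$ whose derivative is homotopic to the constant map $I$. Put
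$$\gamma_1(x,r)=\gamma_0(2x,r+1).$$
Its derivative is $D\gamma_0(2x,r+1)\cdot\mathrm{diag}(2,\dots,2,1)$, which is also homotopic to $I$. Hence there is a smooth regular homotopy $\gamma_s$ of periodic immersions from $\gamma_0$ to $\gamma_1$.

Choose $a_1$ so large that the matrices
$$D\gamma_s+\mathrm{diag}(c,\dots,c,0),\qquad0\le c\le1/a_1,\tag{4}$$
are invertible on the compact set $[0,1]\times T^j\times[-7,7]$. For $m\ge1$ define
$$b^m_s(x,r)=(x/a_m,0)+\gamma_s(x,r).$$
By compactness, these are $A$-bounded regular homotopies for a single $A$. They satisfy property 2, and they satisfy property 3 for a single $R$.

It remains to define $b^0_s$. The map
$$\beta(x,r)=(x,0)+\gamma_0(a_1x,r+1),\qquad|r|<6,$$
differs from the inclusion by a periodic map. It therefore covers a map $T^j\times(-6,6)\to T^j\times\mathbb R$ homotopic to the inclusion. Its derivative is a matrix (4), with $s=0$ and $c=1/a_1$, multiplied by $\mathrm{diag}(a_1,\dots,a_1,1)$. So $\beta$ is an immersion, and letting $c$ decrease to $0$ shows that its derivative is homotopic to $I$.

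By Proposition 5.1, the immersion covered by $\beta$ is regularly homotopic to the inclusion. Lift such a regular homotopy to the universal covers, starting at the inclusion. The lift commutes with the action of $\mathbb Z^j$ and ends at $\beta+(\nu,0)$ for some $\nu\in\mathbb Z^j$. Subtract $(s\nu,0)$ at time $s$, and restrict to $S(5)$. This defines $b^0_s$ with properties 1 and 2. Since $b^0_s$ differs from the inclusion by a periodic map, the remaining bounds hold after enlarging $A$ and $R$. ∎

**Theorem 5.3 (Straightening).** *Let $h:W\to W'$ be as in Data 3.1, and let $N\subseteq W$ be a neighborhood of the core. There is an admissible homeomorphism $g:W\to W'$ which is the identity on the core and is LIP at every point of $W$. The homeomorphism $h^{-1}g$ changes the $\mathbb R^j$-coordinate by at most $1$, and is the identity outside a subset of $N$ which is closed in $\mathbb R^j\times Z$.*

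*Proof.* If $K$ is empty, then so is $K'$, and there is nothing to prove. Otherwise take $A$ and $R$ from Lemma 5.2, then $\delta$ from Proposition 4.3, and then coordinates from Lemma 3.3. All the $b^m_s$ have image in $S(R)$, over which $h$ is $\delta$-controlled. Let $f_m$ be the interpolation associated with $b^m_s$, and put
$$\sigma_m(x,r)=(a_mx,r+m),\qquad g_m=\sigma_m^{-1}f_m\sigma_m.$$
Over $|r+m|\le2$, the maps $g_m^{\pm1}$ change $r$ by at most $\frac1{100}$ and change $x$ by at most $1/(100a_m)$.

*The pieces fit together.* We claim that $g_m=g_{m+1}$ over $|r+m|\le\frac15$. By property 2 of Lemma 5.2, the maps $b^m_1\sigma_m$ and $b^{m+1}_0\sigma_{m+1}$ agree near this slab. Denote their common value by $\beta$.

Suppose that $y$ lies in the slab and $g_{m+1}(k,y)=(k',y')$. By property 1 of Proposition 4.3,
$$h(k,\beta(y))=(k',\beta(y')),\qquad|\sigma_{m+1}(y')-\sigma_{m+1}(y)|<\rho.$$
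Since $a_m\le a_{m+1}$, we also have $|\sigma_m(y')-\sigma_m(y)|<\rho$. By (2) and property 2 of Proposition 4.3, it follows that $g_m(k,y)=(k',y')$. This proves the claim.

The control now implies that $g_m^{-1}=g_{m+1}^{-1}$ over $|r+m|\le\frac16$. Also $g_0^{\pm1}=h^{\pm1}$ over $\frac12\le r\le2$, because $b^0_0$ is the inclusion. Define
$$g=\begin{cases}h&\text{on }W\cap\{r\ge1\},\\ g_m&\text{where }-m\le r\le-m+1,\quad m\ge0,\\ \mathrm{id}&\text{on the core.}\end{cases}$$
Then $g=h$ where $r\ge\frac12$, and $g=g_m$ on the wider band
$$J_m=\{-m-\tfrac15\le r\le-m+\tfrac65\}.$$

Define $\bar g$ on $W'$ in the same way from $h^{-1}$ and the $g_m^{-1}$. It equals $h^{-1}$ where $r\ge\frac12$, and equals $g_m^{-1}$ on the $m$-th band widened by $\frac16$. The maps $g_m^{\pm1}$ change $r$ by at most $\frac1{100}$. By property 3 of Lemma 3.3, $h^{\pm1}$ carries points with $r\ge1$ to points with $r\ge\frac12$. Hence $g$ and $\bar g$ are mutually inverse. They are LIP off the cores, and $g$ is admissible.

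The bijection $h^{-1}g$ is the identity outside the closed set $\{r\le\frac12\}\subseteq N$, which includes the core, and so it preserves that set. It changes $x$ by at most $\frac1{100}+\delta<1$.

*The estimate at the core.* Fix a ball $E\subseteq\mathbb R^j$. Let $V$ be the product of its closed $(R+1)$-neighborhood with $[-R,R]$. Since $h$ is LIP off the core and $V$ is compact, $h$ is $\Lambda$-bi-Lipschitz over $V$ for some $\Lambda$. By property 3 of Lemma 5.2, $V$ contains $b^m_s\big((a_mE)^+\times[-3,3]\big)$ for all $m$ and $s$. Property 3 of Proposition 4.3 therefore gives a constant $\Lambda'$ such that
$$f_m\text{ is }\Lambda'\text{-bi-Lipschitz over }a_mE\times[-2,2]\text{ for every }m.\tag{5}$$

Near the core, $T(x,r)=\tau(x)2^r$. The map $(x,z)\mapsto(x,\tau(x)z)$ is LIP everywhere, including along the core, so we may assume that $\tau=1$.

Let $p_i=(x_i,t_ik_i)$, $i=1,2$, be points near the core with $x_i\in E$ and $t_1\ge t_2\ge0$. By (1), their distance is within a factor $3$ of
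$$D(p_1,p_2)=|x_1-x_2|+(t_1-t_2)+t_2\,d(k_1,k_2).$$
In what follows, $C$ denotes constants independent of the points. Since $a_m$ is comparable to $2^m$, at height $t$ the map $g$ changes $x$ by at most $Ct$ and multiplies $t$ by at most $2$.

Suppose first that $t_2\le2^{-1/5}t_1$. This includes the case in which $p_2$ is on the core. Then $t_1\le C(t_1-t_2)$, so
$$d(gp_1,gp_2)\le|x_1-x_2|+Ct_1\le C\,D(p_1,p_2).$$

Suppose instead that $t_2>2^{-1/5}t_1$. Then both points lie in one band $J_m$, and they and their images lie over $|r+m|\le2$. On that region, $D(p,q)$ is comparable to $2^{-m}$ times the distance from $\sigma_m(p)$ to $\sigma_m(q)$ in the product metric of $K\times P$ or $K'\times P$. The constants in this comparison do not depend on $m$. So (5) gives $d(gp_1,gp_2)\le C\,D(p_1,p_2)$ in this case too.

Thus $g$ is Lipschitz near every point of the core. The same argument applies to $\bar g$. Hence $g$ is a LIP homeomorphism. ∎

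## 6. Approximation of stratum preserving homeomorphisms

In this section we prove Theorem 2.2. The Straightening Theorem requires the core to be a Euclidean space. We therefore cut the lowest stratum into cubes and apply the theorem to their interiors, in order of decreasing dimension. The strata themselves are handled by the relative form of Sullivan's theorem [19], proved in detail by Tukia and Väisälä [20, §4].

**Proposition 6.1 (Sullivan).** *Let $f:M\to M'$ be a homeomorphism between Lipschitz manifolds of dimension other than four which is LIP near a closed set $C$. Let $D\subseteq M$ be compact, and let $V$ be a neighborhood of $D$. Then there are homeomorphisms $u$ of $M$, arbitrarily uniformly close to the identity and equal to it outside $V$, such that $fu$ is LIP near $C\cup D$.*

We need to extend such a homeomorphism over a neighborhood of the stratum without spoiling the higher strata.

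**Lemma 6.2.** *Let $i\ne4$, let $c>0$, and let $Z$ be a cone. Let $f$ be a homeomorphism of $\mathbb R^i$ which is the identity where $|x|\ge2$ and moves points by at most $\eta$. Then $f$ extends to a homeomorphism of $\mathbb R^i\times Z$ which preserves the $Z$-coordinate, is LIP off the core, moves points by at most $4\eta$, and is the identity outside $\{|x|\le3,\ |z|\le c\}$.*

*Proof.* Put $f_0=\mathrm{id}$. For $n\ge1$, Proposition 6.1 provides LIP homeomorphisms $f_n$, equal to the identity where $|x|\ge3$, with $|f_n-f|\le2^{-n}\eta$. The homeomorphism $v_n=f_{n+1}f_n^{-1}$ is bi-Lipschitz and moves points by at most $2^{1-n}\eta$.

Consider the Alexander isotopy $x\mapsto\lambda v_n(x/\lambda)$, $0\le\lambda\le1$, from the identity to $v_n$. It is the identity where $|x|\ge3$ and moves points by at most $2^{1-n}\eta$. Since $v_n^{\pm1}-\mathrm{id}$ is Lipschitz with compact support, this isotopy and its inverse are Lipschitz in $(x,\lambda)$. Composing with $f_n$ gives an isotopy from $f_n$ to $f_{n+1}$.

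Let $F_t$ run through this isotopy at constant speed as $t$ decreases from $2^{-n}c$ to $2^{-n-1}c$. Put $F_t=\mathrm{id}$ for $t\ge c$, and $F_0=f$. Then $F_t\to f$ uniformly as $t\to0$, and $(x,z)\mapsto(F_{|z|}(x),z)$ is the required extension. ∎

Next we adapt Theorem 5.3 to the interior of a cell.

**Lemma 6.3.** *Let $h:X\to Y$ be a stratum preserving homeomorphism. Let $\Delta$ be a compact convex $j$-cell embedded in a stratum of $X$, with interior $\Delta^\circ$, and let $W$ be an open neighborhood of $\Delta^\circ$. Suppose that $W$ and $h(W)$ are identified by LIP homeomorphisms with open neighborhoods of the cores in $\Delta^\circ\times Z$ and $\Delta^\circ\times Z'$, with $x\in\Delta^\circ$ corresponding to $(x,v)$. Suppose also that:*

1. *the strata correspond to products of $\Delta^\circ$ with sets invariant under positive dilations;*
2. *$Z$ and $Z'$ have a common subcone $Z_*$, and $h$ is the identity on $W\cap(\Delta^\circ\times Z_*)$;*
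3. *$h$ is LIP on $W\setminus\Delta^\circ$.*

*Then there is a stratum preserving homeomorphism $u$ of $X$ such that $hu$ is LIP on $W$. It is the identity on $W\cap(\Delta^\circ\times Z_*)$ and outside a compact subset of $W\cup\partial\Delta$.*

*Proof.* Identify $\mathbb R^j$ with $\Delta^\circ$ by $x\mapsto x/(1+|x|)$, followed by a bi-Lipschitz homeomorphism of the closed unit ball onto $\Delta$. This identification is LIP, and the diameter in $X$ of the image of the unit ball about $x$ tends to $0$ as $x\to\infty$.

Choose $N=\{|z|\le t(x)\}\subseteq W$, with $t$ continuous and positive, so thin that the diameter in $X$ of its slice over $x$ tends to $0$ as $x\to\infty$. Then $N\cup\partial\Delta$ is compact.

Apply Theorem 5.3, with the partitions given by the strata and with $K_*$ the link of $Z_*$. Let $u=h^{-1}g$ on $W$, and let $u$ be the identity elsewhere. The maps $u^{\pm1}$ preserve $N$ and change $x$ by at most $1$. Their displacement in $X$ therefore tends to $0$ as one approaches $\partial\Delta$. So they are continuous there, and $u$ is a homeomorphism. ∎

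The only points at which $h$ can be LIP and $hu$ fail to be LIP are the points of $\partial\Delta$.

**Proof of Theorem 2.2.** We replace $h$ repeatedly by $hu$, with $u$ close to the identity, and keep the name $h$.

Some of the replacements are infinite compositions, which are justified as follows. We may assume that $\epsilon$ is $1$-Lipschitz and that the closed balls of radius $2\epsilon(x)$ about $x$ are compact. Suppose that $u_1,u_2,\dots$ have a locally finite family of supports, and that $u_\alpha$ moves $x$ by at most $c_\alpha\epsilon(x)$, where $\sum c_\alpha\le\frac1{10}$. Then all the partial compositions and their inverses move $x$ by less than $\epsilon(x)$. Hence they are locally eventually constant, and $u_1u_2\cdots$ is a homeomorphism. It suffices, then, to show that each individual change can be made as small as we please.

We argue by induction on the number of nonempty strata. Let $B=X_i$ be the lowest one. It is closed in $X$.

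*Step 1: making $h$ LIP off $B$.* Apply the inductive hypothesis to $X\setminus B$, with a control function at most $d(\cdot,B)/2$. The resulting homeomorphism extends by the identity over $B$. So we may assume that $h$ is LIP on $X\setminus B$.

*Step 2: making $h|B$ LIP.* If $h|B$ is already LIP, as it is when $i=4$, we omit this step. Otherwise, cover $B$ by compact sets $D_1,D_2,\dots$, each of which is the unit ball of $\mathbb R^i\times v$ in a LIP chart containing a set $\{|x|\le3,\ |z|\le c\}$. We choose these larger sets to form a locally finite family in $X$.

Suppose that $h|B$ is LIP near $C=D_1\cup\dots\cup D_{\alpha-1}$. Proposition 6.1 gives a small homeomorphism $f$ of $B$, supported in the ball of radius $2$ of the $\alpha$-th chart, such that $(h|B)f$ is LIP near $C\cup D_\alpha$. Extend $f$ by Lemma 6.2 to a small stratum preserving homeomorphism $u_\alpha$ of $X$. Then $hu_\alpha$ is still LIP off $B$.

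After all these replacements, $h$ is LIP on $X\setminus B$ and its restriction to $B$ is LIP.

*Step 3: making $h$ LIP at the points of $B$.* This step does not change $h|B$. Near any point of $B$, choose LIP charts for $X$ and $Y$ with values in $\mathbb R^i\times Z$ and $\mathbb R^i\times Z'$. In these charts $h|B$ is a LIP embedding $f$ of an open subset of $\mathbb R^i$. After shrinking the second chart and composing it with $f^{-1}\times\mathrm{id}$, we may assume that $h|B$ is the identity in the charts. Cover $B$ by compact subsets $D_1,D_2,\dots$ of $B$ lying in a locally finite family of such charts.

Suppose that $h$ is LIP at every point of $C=D_1\cup\dots\cup D_{\alpha-1}$. Divide the space $\mathbb R^i$ of the $\alpha$-th chart into a grid of small cubes. By a *cube* we mean a closed cell of this grid, of any dimension. Let $\Sigma$ be the union of the $i$-cubes meeting $D_\alpha$.

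The set of points at which $h$ is LIP is open. We can therefore take the grid so fine that every cube meeting $\Sigma$ lies in the chart, and that $h$ is LIP at all points of every cube meeting both $\Sigma$ and $C$.

Let $\mathcal Q$ be the finite set of cubes which lie in $\Sigma$ and meet $C\cup D_\alpha$. We apply Lemma 6.3 to the members of $\mathcal Q$ in order of decreasing dimension. Near the interior of a $j$-cube $\Delta$, the two charts have the form
$$\Delta^\circ\times(\mathbb R^{i-j}\times Z)\qquad\text{and}\qquad\Delta^\circ\times(\mathbb R^{i-j}\times Z').$$
We take $Z_*=\mathbb R^{i-j}\times v$. Conditions 1 and 2 of the lemma then hold, and the resulting homeomorphism is the identity on $B$.

To verify condition 3 for a thin neighborhood $W$ of $\Delta^\circ$, note first that $h$ remains LIP off $B$ throughout. It remains to consider the interiors of the cubes $\Delta'$ having $\Delta$ as a proper face. Such a cube meets $C\cup D_\alpha$, and there are two cases.

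- If $\Delta'\subseteq\Sigma$, then $\Delta'\in\mathcal Q$, and it has already been treated. Later applications of the lemma can destroy the LIP property only on cubes of smaller dimension. So $h$ is still LIP at the interior points of $\Delta'$.
- If $\Delta'\not\subseteq\Sigma$, then $\Delta'$ misses $D_\alpha$, so it meets both $C$ and $\Sigma$. Hence $h$ was LIP at its points to begin with. Its interior is disjoint from $\Sigma$, and the LIP property is never destroyed outside $\Sigma$.

Thus the lemma applies at every stage. A point of $C\cup D_\alpha$ lies either in $C\setminus\Sigma$ or in the interior of a member of $\mathcal Q$. At the end, therefore, $h$ is LIP at every point of $C\cup D_\alpha$.

For cubes of the same dimension, the neighborhoods $W$ can be chosen pairwise disjoint, with diameters comparable to the mesh of the grid. The total displacement is then at most $i+1$ times the largest of these diameters, and so is as small as we please.

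Doing this for $\alpha=1,2,\dots$ makes $h$ LIP everywhere. Steps 1 and 3 do not move points of $B$, which proves the last assertion of the theorem. ∎

## 7. Stratifications of polyhedra

We now prove the remaining results of §2. If $\Delta$ is a simplex of a polyhedron $X$, then near $\Delta^\circ$ the space $X$ coincides with $\Delta^\circ\times Z_\Delta$. Here the *normal cone* $Z_\Delta$ is the union of the cones orthogonal to $\Delta$ determined by the simplices containing $\Delta$. This identification is LIP, and each open simplex corresponds to the product of $\Delta^\circ$ with a set invariant under positive dilations.

The topological half of the following lemma is well known (compare [9]).

**Lemma 7.1.** *The intrinsic strata of a polyhedron form a locally conelike polyhedral stratification, which is preserved by every homeomorphism of polyhedra. The Lipschitz strata form a Lipschitz conelike polyhedral stratification, which is preserved by every bi-Lipschitz homeomorphism of polyhedra.*

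*Proof.* We treat both equivalence relations together. Points of the same open simplex are equivalent. So each class is a union of open simplices, and its covering dimension is the largest dimension of a simplex in it. Write $e(x)$ for the dimension of the class of $x$. Homeomorphisms of the relevant kind carry classes to classes, and hence preserve $e$.

Let $e(x)=i$. Then $x$ is equivalent to an interior point $y$ of an $i$-simplex $\Delta$. Every point near $y$ and outside $\Delta^\circ$ lies in an open simplex of larger dimension, and so has $e>i$. Thus $\Delta^\circ\times Z_\Delta$ gives a chart at $y$.

The equivalence between neighborhoods of $x$ and $y$ sends each point to an equivalent one, so it carries this chart to a chart at $x$. In the Lipschitz case this chart is LIP. In particular $e\ge e(x)$ near $x$. The sets $\{e\le i\}$ are therefore closed, and hence are subcomplexes. ∎

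**Proof of Theorem 2.4.** Necessity follows from Lemma 7.1. Sufficiency follows from Lemma 7.1 and Theorem 2.2, since a LIP homeomorphism of compact spaces is bi-Lipschitz. ∎

**Proof of Theorem 2.3.** We use downward induction on $i$. Assume that $X\setminus X^i$ is Lipschitz conelike, and let $x\in X_i$. We must find a LIP chart at $x$.

The component of $X_i$ containing $x$ contains an open $i$-simplex. Let $Z$ be its normal cone. The points of this open simplex have LIP charts with values in $\mathbb R^i\times Z$. By the inductive hypothesis, and by invariance under translations and dilations, $\mathbb R^i\times(Z\setminus v)$ is Lipschitz conelike.

By local homogeneity, there is a stratum preserving open embedding $h:U\to\mathbb R^i\times Z$ of an open neighborhood $U$ of $x$. Put $B=U\cap X_i$. Since $X_4$ is closed, we may assume that $U\setminus B$ misses $X_4$.

Shrink $U$, without changing $B$, so that $h(U)\subseteq h(B)\times Z$. Composing with $(h|B)^{-1}\times\mathrm{id}$, we may regard $h$ as an open embedding
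$$h:U\to B\times Z$$
which is the identity on $B$. We give $B$ its metric from $X$. Because $B$ is a Lipschitz manifold, $B\times(Z\setminus v)$ is Lipschitz conelike. Apply Theorem 2.2 to the restriction of $h$ to $U\setminus B$, with a control function at most $d(\cdot,B)/2$. After this we may assume that $h$ is LIP off $B$.

Subdivide $X$ so that $x$ is a vertex whose closed star lies in $U$. Let $\Delta$ be a simplex of $X^i$ containing $x$, and let $Z_*$ be its normal cone in $X^i$. Near $\Delta^\circ$, the source and target of $h$ are
$$\Delta^\circ\times Z_\Delta\qquad\text{and}\qquad\Delta^\circ\times(Z_*\times Z),$$
and $h$ is the identity on $\Delta^\circ\times Z_*$.

Apply Lemma 6.3 to these simplices in order of decreasing dimension. Condition 3 holds at each stage, because every simplex of $X^i$ having $\Delta$ as a proper face also contains $x$ and has already been treated. The last simplex is $x$ itself, so the final map is LIP at $x$. Composing it with the product of a LIP chart of $B$ and the identity of $Z$ gives the required chart. ∎

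**Proof of Theorem 2.1.** Give $X$ and $Y$ their intrinsic stratifications. By Lemma 7.1 these are locally homogeneous and are preserved by $h$. In particular $Y_4$ is empty. By Theorem 2.3, both spaces are Lipschitz conelike. Theorem 2.2 now gives homeomorphisms $u$ of $X$, arbitrarily close to the identity, such that $hu$ is bi-Lipschitz.

The homeomorphism group of a compact polyhedron is locally contractible, by Siebenmann [17]. So $u$ is isotopic to the identity once it is close enough. ∎

**Proof of Corollary 2.5.** We use Quinn's homogeneity theorem [15]. It states that in a manifold stratified pair whose top stratum has dimension at least five, any two points in the same component of a stratum are related by a stratum preserving homeomorphism. (For the lower stratum this also follows from [8, Corollary 2.4].)

The four-dimensional stratum of each pair is empty or equal to $B$, and so is closed. By Theorem 2.3, both pairs are Lipschitz conelike. A germ equivalence is the identity on $B$, so Theorem 2.2 replaces it by a LIP homeomorphism which is still the identity on $B$. This is bi-Lipschitz on any smaller neighborhood of $B$ with compact closure in its domain. ∎

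## 8. Examples

The first three examples illustrate the theorems. The last two show that the hypotheses of Theorem 2.1 cannot be removed.

**8.1. Milnor's complexes.** For $q=1,2$, let $X_q$ be obtained from $L(7,q)\times D^4$ by coning off the boundary. Milnor [13] showed that $X_1$ and $X_2$ are homeomorphic but not PL homeomorphic. Their intrinsic strata are a point and a PL $7$-manifold. Every homeomorphism between them is therefore a limit of bi-Lipschitz homeomorphisms. In particular, the conclusion of Theorem 2.1 cannot be improved to PL.

**8.2. Iterated suspensions.** Let $F$ and $F'$ be closed connected PL manifolds of dimension $d\ge1$, where $F$ is not a homology sphere. Let $k\ge1$ with $d+k\ne4$. *If the joins $S^{k-1}*F$ and $S^{k-1}*F'$ are homeomorphic, then they are bi-Lipschitz homeomorphic.*

Indeed, local homology shows that a homeomorphism $h$ between them preserves $S^{k-1}$. After composing with the join of $(h|S^{k-1})^{-1}$ and the identity, we may assume that $h$ is the identity there. Theorem 2.2 then applies. The same proof works for homology spheres, provided that $h$ is assumed to preserve $S^{k-1}$.

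**8.3. Semialgebraic sets.** A compact semialgebraic set is the image of a polyhedron under a semialgebraic homeomorphism [3]. This homeomorphism and its inverse are Hölder, by the Łojasiewicz inequality [12]. Consequently, two homeomorphic compact semialgebraic sets whose triangulations satisfy the hypotheses of Theorem 2.1 are bi-Hölder homeomorphic.

**8.4. Double suspensions.** Let $H$ be a homology $3$-sphere which is not simply connected. By the theorem of Edwards and Cannon [4], $S^1*H$ is homeomorphic to $S^5$, so it has a single intrinsic stratum, of dimension five. It is not a Lipschitz manifold [18], and hence is not bi-Lipschitz homeomorphic to the boundary of a $6$-simplex.

**8.5. Dimension four.** Donaldson and Sullivan [5] found closed smooth $4$-manifolds which are homeomorphic but not quasiconformally equivalent. Smooth triangulations of these are homeomorphic polyhedra, each with a single intrinsic stratum which is a PL manifold. They are not bi-Lipschitz homeomorphic.
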